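\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{claim}{Claim}
\newtheorem{introtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newenvironment{claimproof}
  {\proof\renewcommand*\qedsymbol{$\square$ (claim)}}
  {\endproof}

\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\NTP}{\mathrm{NTP}_2}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\cd}{cd}
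\DeclareMathOperator{\Th}{Th}

\title[Automatic definability of valuations]{Automatic Definability of Valuations in NIP and $\NTP$ Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an arbitrary valuation on an NIP field is externally definable if its residue field has cohomological dimension greater than one, and that it induces a definable topology if its henselization has cohomological dimension greater than one. No henselianity, largeness or finiteness of rank is assumed, and the same holds for $\NTP$ and $k$-dependent fields. We deduce that every residue field of an NIP field is NIP or has dimension at most one, and that an $\NTP$ field has finitely many real places and defines all its archimedean orderings.
\end{abstract}

\maketitle

\section{Introduction}

Which valuations can be recovered from the theory of a dependent field? Halevi and Hasson \cite[Theorem 2]{HH} showed that strong dependence passes from a valued field $(K,v)$ to its henselization, and Anscombe and Jahnke \cite{AJ} did the same for NIP. In both results $v$ is given as part of the structure. The motivation was Shelah's conjecture, which predicts that an infinite NIP field is separably closed, real closed or henselian. The first step towards that conjecture is to find a definable valuation, or a definable V-topology, in the pure field (see \cite{DHK,HHJ}).

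This step has been carried out under two kinds of hypotheses. For henselian valuations there are the definability theorems of Jahnke and Koenigsmann \cite{JK}, and Jahnke's theorem that adding a henselian valuation to a pure NIP field preserves NIP \cite{Jah}. For fields of finite dp-rank there is Johnson's proof of the conjecture \cite{JoV,JoVI}. Some hypothesis is needed. Conant, Freitag, Terry, Tran, Walsberg and Ye \cite{new} have just constructed a stable field of characteristic $0$ which is not algebraically closed, using the recently announced proof of the geometric Lang conjecture. That field is NIP, and being stable it has no non-trivial definable valuation.

We show that a purely algebraic hypothesis on the valuation suffices, in every NIP field and well beyond. Call a field \emph{moderate} if its theory in the language of rings is $\NTP$, or is $k$-dependent for some $k$. Following Serre, a field has \emph{dimension $\le 1$} if all its algebraic extensions have trivial Brauer group. Every field of cohomological dimension $>1$ has dimension $>1$, and for perfect fields the two conditions agree. In what follows, definability always refers to the language of rings, with parameters.

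\begin{introtheorem}\label{T:A}
Let $K$ be a moderate field and let $v$ be any valuation on $K$, with valuation ring $\cO$ and maximal ideal $\cM$.
\begin{enumerate}
\item If the residue field $Kv$ has dimension $>1$, then there is a definable set $X$ with $\cM\subseteq X\subseteq\cO$, and $\cO$ is externally definable.
\item If $v$ is non-trivial and the henselization $K^h$ has dimension $>1$, then the topology of $v$ is definable.
\end{enumerate}
Moreover, the topology of every ordering of $K$ is definable.
\end{introtheorem}

The reason is that such valuations are scarce. Say that a field is \emph{$n$-deficient} if the norm map of some simple extension of degree $n$ is not surjective. Every field of dimension $>1$ has a finite extension which is $n$-deficient for some $n$.

\begin{introtheorem}\label{T:B}
Let $K$ be a moderate field. For every $n$ there is a number $w(n)$, depending only on $\Th(K)$, such that $K$ has at most $w(n)$ pairwise incomparable valuation rings with $n$-deficient residue field.
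\end{introtheorem}

As a consequence, the transfer theorems of \cite{HH} and \cite{AJ} hold with a hypothesis on the pure field alone.

\begin{introtheorem}\label{T:C}
Let $K$ be an NIP (respectively, strongly dependent) field and let $v$ be any valuation on $K$. Assume that
\begin{enumerate}
\item $Kv$ has dimension $>1$, or
\item $v$ has rank one and $\cd_\ell(K^h)>1$ for some prime $\ell\ne\operatorname{char}Kv$.
\end{enumerate}
Then $(K,v)$, $(K^h,v)$ and $Kv$ are NIP (respectively, strongly dependent).
\end{introtheorem}

These results are unconditional; in particular they do not use \cite{new} or Lang's conjecture. They do not assert that $v$ is henselian. They also say nothing about Brauer classes which split over every henselization and every real closure, and we leave that case open (see the question at the end of the paper).

The proof has two steps. In Section \ref{s:count} we write down a polynomial over $\ZZ$ whose values are norms from several prescribed algebras at once, and which reduces to its last argument where those algebras degenerate. Together with weak approximation, this turns incomparable valuations into a failure of the chain conditions of \cite{BS,CKS,Hem}. In Section \ref{s:define} we turn the resulting finiteness into definability by means of Craig's interpolation theorem.

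Both steps have precedents. Norm groups were used to study Brauer groups of supersimple fields by Pillay, Scanlon and Wagner \cite{PSW}. Johnson \cite{JoI} used chain conditions to exclude incomparable \emph{definable} valuations on NIP fields of positive characteristic. Beth's theorem was applied to henselian valuations by Prestel \cite{Pre}, and to field topologies by Johnson \cite{JoV}.

In Section \ref{s:app} we show that a moderate field has only finitely many real places, and that all its archimedean orderings are definable. We also show that a moderate algebraic extension of $\QQ$ has cohomological dimension $\le1$ unless it defines the topology of one of its places, and that the fraction field of a Noetherian domain of dimension at least two is never moderate.

\section{Preliminaries}

\subsection{Valued fields}
For a valued field $(K,v)$ we write $vK$ for the value group, $Kv$ for the residue field, $\cO$ for the valuation ring and $\cM$ for its maximal ideal. A bar denotes reduction modulo $\cM$. The maximal ideal of any other valuation ring $\cV$ is written $\cM_\cV$. If $\cV\subseteq\cO$, then $\cM\subseteq\cM_\cV$. The valuation rings containing a given one form a chain. An \emph{antichain} is a set of pairwise incomparable valuation rings of $K$.

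We use the following standard facts from \cite[Chapters 2--4]{EP}.

\begin{fact}\label{F:val}
\begin{enumerate}
\item If $\cO_1,\dots,\cO_r$ is an antichain, with residue fields $k_1,\dots,k_r$, then the map $\bigcap_i\cO_i\to\prod_ik_i$ is surjective.
\item If two non-trivial valuations induce distinct topologies on $K$, then every non-empty open set of the first topology meets every non-empty open set of the second.
\item Every finite extension of $Kv$ is the residue field of a finite extension of $(K,v)$ with value group $vK$.
\item (Krasner) Let $E$ be henselian and let $f\in E[T]$ be monic, separable and irreducible. Then $E[T]/(g)\cong E[T]/(f)$ over $E$ for all monic $g$ of the same degree sufficiently close to $f$.
\end{enumerate}
\end{fact}

\subsection{Norm groups}
Let $F$ be a field and let $f\in F[T]$ be monic of degree $n\ge2$. We do not assume that $f$ is irreducible or separable. Let
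\[
N_f\colon F[T]/(f)\to F
\]
be the norm, that is, the determinant of multiplication. It is given by a polynomial over $\ZZ$ in the coefficients of $f$ and the coordinates of the argument. Let $H_f(F)$ be the set of non-zero values of $N_f$. It is a subgroup of $F^\times$, definable uniformly in the coefficients of $f$. We identify monic polynomials of degree $n$ with points of $F^n$.

\begin{definition}
Let $D_n(F)$ be the set of pairs $(f,b)$ where $f$ is monic and irreducible of degree $n$ and $b\in F^\times\setminus H_f(F)$.
\begin{enumerate}
\item The field $F$ is \emph{$n$-deficient} if $D_n(F)\neq\emptyset$.
\item A valuation ring is \emph{residually $n$-deficient} if its residue field is $n$-deficient.
\item The topology of a non-trivial valuation on $F$ is \emph{$n$-deficient} if $D_n(F)$ has non-empty interior in $F^n\times F$.
\end{enumerate}
\end{definition}

Being residually $n$-deficient is a first order property of the valued field.

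\begin{fact}\cite[II.3.1]{Ser}\label{F:serre}
A field $F$ has dimension $\le1$ if and only if the norm $F''\to F'$ is surjective for every finite separable $F'/F$ and every finite Galois $F''/F'$. Such a field has cohomological dimension $\le1$.
\end{fact}

\begin{lemma}\label{L:reduce}
Let $(K,v)$ be a valued field, $f\in\cO[T]$ monic of degree $n$, and $b\in\cO$. If $(\bar f,\bar b)\in D_n(Kv)$, then $b\notin H_f(K)$.
\end{lemma}
\begin{proof}
Suppose $b=N_f(x)$. Write $x=\lambda y$, where $\lambda\in K^\times$ and $y\in\cO[T]/(f)$ has non-zero reduction. Since $Kv[T]/(\bar f)$ is a field, $N_f(y)$ is a unit. As $b=\lambda^nN_f(y)$ is also a unit, so is $\lambda$. Thus $\bar b=N_{\bar f}(\bar\lambda\bar y)$, a contradiction.
\end{proof}

The next two lemmas provide deficient topologies.

\begin{lemma}\label{L:hens}
Let $v$ be a non-trivial valuation on $K$ such that $K^h$ has dimension $>1$. Then there is a finite extension $(K',v')$ of $(K,v)$ whose topology is $n$-deficient for some $n$.
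\end{lemma}
\begin{proof}
By Fact \ref{F:serre} there are a finite extension $E$ of $K^h$ and a pair $(f,b)\in D_n(E)$ with $f$ separable. Choose $\theta\in E[T]/(f)$ of trace $1$. Then
\[
N_f(1+s\theta)=1+s+a_2s^2+\dots+a_ns^n
\]
for some $a_i\in E$. Let $\varepsilon\ne0$ be so small that all $a_i\varepsilon^{i-1}$ lie in the maximal ideal. By Hensel's lemma, the equation $z+\sum_{i\ge2} a_i\varepsilon^{i-1}z^i=1$ has a solution in $E$. For this solution $N_f(1+\varepsilon z\theta)=1+\varepsilon$.

So $H_f(E)$ is an open subgroup of $E^\times$, and its other cosets are open too. By Fact \ref{F:val}(4), $(f,b)$ is an interior point of $D_n(E)$.

Let $K'\subseteq E$ be generated over $K$ by $b$ and the coefficients of $f$, and let $v'$ be the induced valuation. A pair over $K'$ which lies in $D_n(E)$ also lies in $D_n(K')$. Since $E/K'$ is algebraic, $v'K'$ is cofinal in the value group of $E$. Hence $(f,b)$ is an interior point of $D_n(K')$.
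\end{proof}

\begin{lemma}\label{L:ram}
Let $(K,v)$ be a valued field and $\ell$ a prime. Assume that
\begin{enumerate}
\item[(a)] $\dim_{\mathbb F_\ell}vK/\ell vK\ge2$, or
\item[(b)] $vK\ne\ell vK$ and $Kv$ has a simple extension of degree $\ell$.
\end{enumerate}
Then the topology of $v$ is $\ell$-deficient. In particular, $K$ is $\ell$-deficient.
\end{lemma}
\begin{proof}
In case (a) choose $\alpha,\beta\in vK$ independent modulo $\ell vK$. Consider the polynomials $g=T^\ell+\sum_{i<\ell}g_iT^i$ with
\[
v(g_0)=\alpha,\qquad \ell v(g_i)>(\ell-i)\alpha\quad\text{for }0<i<\ell .
\]
Every root of such a $g$ has value $\alpha/\ell$. So $L=K[T]/(g)$ is a field with value group $vL=vK+\ZZ\,\alpha/\ell$.

In case (b) choose $\beta\in vK\setminus\ell vK$. Consider the monic $g\in\cO[T]$ reducing to a fixed irreducible polynomial of degree $\ell$. Then $L=K[T]/(g)$ is a field with $vL=vK$.

In both cases $g$ ranges over a non-empty open set, and $v$ extends uniquely to $L$ by the fundamental inequality. Thus $v(N_g(x))=\ell v(x)\in\ell vL$ for $x\ne0$, whereas $\beta\notin\ell vL$. So $(g,c)\in D_\ell(K)$ whenever $v(c)=\beta$.
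\end{proof}

Deficiency of a topology becomes residual deficiency after coarsening.

\begin{lemma}\label{L:coarsen}
Assume that the topology of $(K,v)$ is $n$-deficient. Then there is a non-zero $d\in\cM$ such that, in every elementary extension $(K^*,\cO^*)$ of $(K,\cO)$, the valuation ring $\cO^*[1/d]$ is residually $n$-deficient.
\end{lemma}
\begin{proof}
Let $(f,b)$ be an interior point of $D_n(K)$. Choose a non-zero $d\in\cM$ such that $b$, $b^{-1}$ and the coefficients of $f$ lie in $d^{-1}\cO$, and such that
\[
(g,c)\in D_n(K)\quad\text{whenever } g-f\in d\cO[T]\text{ and } c-b\in d\cO ,
\]
where $g$ is monic of degree $n$. The same then holds in $(K^*,\cO^*)$.

Put $\cV=\cO^*[1/d]$, so that $\cM_\cV=\bigcap_md^m\cO^*\subseteq d\cO^*$. Then $f\in\cV[T]$ and $b\in\cV^\times$. If $f$ were reducible modulo $\cM_\cV$, lifting the factors would give a reducible $g$ with $(g,b)\in D_n(K^*)$. If the residue of $b$ were a norm, lifting would give $c\in H_f(K^*)$ with $(f,c)\in D_n(K^*)$. Both are absurd. So the reduction of $(f,b)$ witnesses that the residue field of $\cV$ is $n$-deficient.
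\end{proof}

\subsection{Model theory}
A formula $\varphi(x;y)$ has $\mathrm{TP}_2$ if there are $m$ and an array $(a_{ij})_{i,j<\omega}$ such that each row $\{\varphi(x;a_{ij}):j<\omega\}$ is $m$-inconsistent, while $\{\varphi(x;a_{i\eta(i)}):i<\omega\}$ is consistent for every $\eta\colon\omega\to\omega$.

A formula $\psi(x;z_1,\dots,z_k)$ has $\mathrm{IP}_k$ if there are infinite sequences $(z^1_i)_i,\dots,(z^k_i)_i$ such that every subset of $\omega^k$ has the form
\[
\{s:\ \psi(x;z^1_{s_1},\dots,z^k_{s_k})\}
\]
for some $x$. A theory is $\NTP$, respectively $k$-dependent, if no formula has the corresponding property. NIP is the same as $1$-dependence. Moderation depends only on the theory of the field, and it passes to finite extensions because they are interpretable.

A subset of $K$ is \emph{externally definable} if it is the trace on $K$ of a set definable in an elementary extension. A field topology is \emph{definable} if $0$ has a uniformly definable basis of neighbourhoods.

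Besides Craig's interpolation theorem, we use Robinson's joint consistency theorem in the following form (for both see \cite[Section 2.2]{CK}).

\begin{fact}\label{F:rob}
Let $K_1,K_2$ be elementary extensions of the field $K$. Let $\mathcal K_1,\mathcal K_2$ be expansions of $K_1,K_2$ whose languages have only the ring symbols in common. Then some elementary extension of $\mathcal K_1$ can be expanded to a model of the theory of $\mathcal K_2$ with constants for the elements of $K$.
\end{fact}

\section{Counting valuations}\label{s:count}

Fix $n\ge2$ and put $f^\circ=T^n-T^{n-1}$.

\begin{lemma}\label{L:poly}
For every $m\ge0$ there is a polynomial $P_m(f_1,\dots,f_m,y)$ over $\ZZ$, in the coefficients of $m$ monic polynomials of degree $n$ and one further variable $y$, with the following properties.
\begin{enumerate}
\item Over any field $F$, every non-zero value $P_m(f_1,\dots,f_m,y)$ lies in $\bigcap_{i\le m}H_{f_i}(F)$.
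\item $P_m(f^\circ,\dots,f^\circ,y)=y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $R$ be a commutative ring containing $y$ and the coefficients of the $f_i$. The algebra
\[
A=R[T_1,\dots,T_m]/(f_1(T_1),\dots,f_m(T_m))
\]
is free of finite rank over $R$. Define
\[
P_m(f_1,\dots,f_m,y)=N_{A/R}\bigl(1+(y-1)(T_1\cdots T_m)^{n-1}\bigr).
\]
Norms commute with base change, so this is a polynomial over $\ZZ$. For each $i$, the algebra $A$ is free of finite rank over $R[T_i]/(f_i)$. So (1) follows from transitivity of the norm.

For (2), note that $R[T]/(f^\circ)\cong R\times R[T]/(T^{n-1})$, with $T^{n-1}$ corresponding to $(1,0)$. Thus if all $f_i$ equal $f^\circ$, then $\epsilon=(T_1\cdots T_m)^{n-1}$ is an idempotent and $\epsilon A$ has rank one. The element $y\epsilon+(1-\epsilon)$ therefore has norm $y$.
\end{proof}

\begin{proposition}\label{P:pattern}
Let $K$ be a field and let $N,k\ge1$.
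\begin{enumerate}
\item If $K$ has an antichain of $N^2$ residually $n$-deficient valuation rings, then the formula $x\in cH_f$, with parameters $(f,c)$, has an $N\times N$ array with $2$-inconsistent rows and consistent paths.
\item If $K$ has such an antichain of size $N^k$, then the formula
\[
\psi(x,g;z_1,\dots,z_k):\qquad x\in H_{f^\circ+z_1\cdots z_k(g-f^\circ)}
\]
shatters a $k$-dimensional grid of side $N$. Here $g$ ranges over monic polynomials of degree $n$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $(\cO_s)_s$ be the antichain and $R=\bigcap_s\cO_s$. For each $s$ fix a pair $(g_s,b_s)$ in $D_n$ of the residue field of $\cO_s$. By Fact \ref{F:val}(1) we may prescribe all residues of an element of $R$, and hence all reductions of a monic polynomial over $R$.

(1) Index the antichain by pairs $(i,j)$ with $1\le i,j\le N$. Choose monic $f_i\in R[T]$ of degree $n$ and $y_{ij}\in R$ such that
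\begin{itemize}
\item $f_i$ reduces to $g_{ij}$ at $(i,j)$ for every $j$, and to $f^\circ$ at $(i',j)$ for $i'\ne i$;
\item $y_{ij}$ reduces to $b_{ij}$ at $(i,j)$, and to $1$ at $(i,j')$ for $j'\neq j$.
\end{itemize}
Set
\[
c_{ij}=P_{N-1}\bigl((f_{i'})_{i'\ne i},\,y_{ij}\bigr)\in R .
\]
At each index $(i,j')$, all the $f_{i'}$ with $i'\neq i$ reduce to $f^\circ$. So $c_{ij}$ and $y_{ij}$ have the same residue there, by Lemma \ref{L:poly}(2). In particular $c_{ij}\ne0$, and therefore $c_{ij}\in H_{f_{i'}}(K)$ for all $i'\ne i$.

If $j\ne j'$, then $c_{ij}/c_{ij'}$ reduces to $b_{ij}$ at $(i,j)$. By Lemma \ref{L:reduce} it does not lie in $H_{f_i}(K)$. Hence, for fixed $i$, the cosets $c_{ij}H_{f_i}(K)$ are pairwise disjoint. On the other hand, for any function $\eta$ the product $\prod_{i'}c_{i'\eta(i')}$ lies in $c_{i\eta(i)}H_{f_i}(K)$ for every $i$.

(2) Index the antichain by $s\in\{1,\dots,N\}^k$. Choose a monic $g\in R[T]$ of degree $n$ and $b\in R$ which reduce to $g_s$ and $b_s$ at every $s$. Choose $z^l_i\in R$ whose residue at $s$ is $1$ if $s_l=i$ and $0$ otherwise. Then
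\[
f_s=f^\circ+z^1_{s_1}\cdots z^k_{s_k}(g-f^\circ)
\]
reduces to $g_s$ at $s$, and to $f^\circ$ at all other indices.

Given a proper subset $S$ of the index set, let $x_S=P_{|S|}((f_s)_{s\in S},b)$. At every $t\notin S$ the residue of $x_S$ is $b_t$. So $x_S\ne0$, and $x_S\notin H_{f_t}(K)$ by Lemma \ref{L:reduce}. By Lemma \ref{L:poly}(1), $x_S\in H_{f_s}(K)$ for $s\in S$. For the full index set take $x_S=1$.
\end{proof}

The formulas in Proposition \ref{P:pattern} are in the language of rings and do not depend on $N$. By compactness we obtain the following, which contains Theorem \ref{T:B}.

\begin{corollary}\label{C:width}
Let $K$ be moderate. For every $n$ there is $w(n)$ such that no field elementarily equivalent to $K$ has an antichain of more than $w(n)$ residually $n$-deficient valuation rings.
\end{corollary}

\begin{corollary}\label{C:fintop}
A moderate field has at most $w(n)$ valuation topologies which are $n$-deficient.
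\end{corollary}
\begin{proof}
Let $\cO_1,\dots,\cO_r$ induce distinct $n$-deficient topologies, and let $d_i$ be given by Lemma \ref{L:coarsen}. Pass to an $\aleph_1$-saturated elementary extension of $(K,\cO_1,\dots,\cO_r)$ and put $\cV_i=\cO_i^*[1/d_i]$. These rings are residually $n$-deficient.

Let $i\ne j$. By Fact \ref{F:val}(2), for each $m$ there is an element of $\cO_i$ outside $d_j^{-m}\cO_j$. By saturation $\cO_i^*\not\subseteq\cV_j$. So the $\cV_i$ form an antichain, and $r\le w(n)$.
\end{proof}

\section{Defining valuations}\label{s:define}

We come to the central argument.

\begin{theorem}\label{T:sandwich}
Let $K$ be moderate and let $\cO$ be a valuation ring of $K$. Assume that some finite extension of its residue field is $n$-deficient. Then there is a definable $X\subseteq K$ with $\cM\subseteq X\subseteq\cO$.
\end{theorem}
\begin{proof}
By Fact \ref{F:val}(3) there is a finite extension $(K',\cO')$ with $\cO'$ residually $n$-deficient. The field $K'$ is moderate. If $X'\subseteq K'$ works for $\cO'$, then $X'\cap K$ is definable in $K$ and works for $\cO$. So we may assume that $\cO$ is residually $n$-deficient.

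For a fixed ring formula $\theta(x,y)$, the existence of a tuple $a$ with $\cM\subseteq\theta(K,a)\subseteq\cO$ is a first order property of $(K,\cO)$. We may therefore replace $(K,\cO)$ by an elementary extension.

By Corollary \ref{C:width} there is a largest $r$ such that some elementary extension of the field $K$ has an antichain of $r$ residually $n$-deficient valuation rings. By Fact \ref{F:rob} we may assume that $K$ itself has such an antichain $\cO_1,\dots,\cO_r$.

By maximality, $\cO$ is comparable with one of these rings, say with $\cO_1$. Let $\cV$ be the smaller of $\cO$ and $\cO_1$. Then $\cV,\cO_2,\dots,\cO_r$ is again an antichain, because the valuation rings containing $\cV$ form a chain. Since $\cM\subseteq\cM_\cV$ and $\cV\subseteq\cO$, it suffices to prove the theorem for $\cV$. So we may assume that $\cO=\cO_1$.

By Fact \ref{F:val}(1) choose $z$ with residue $0$ at $\cO_1$ and residue $1$ at $\cO_j$ for $j\ge2$. Put $e=z/(1-z)$. Then
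\[
e\in\cM\qquad\text{and}\qquad e\notin\cO_j\ \text{ for } j\ge2 .
\]
Let $\Sigma$ be the elementary diagram of the field $K$. For a new unary predicate $U$, let $\sigma(U)$ be the sentence saying that $U$ is a residually $n$-deficient valuation ring and $e\in\cM_U$.

\begin{claim}
In every model of $\Sigma\cup\{\sigma(U),\sigma(U')\}$ we have $\cM_U\subseteq U'$.
\end{claim}
\begin{claimproof}
Apply Fact \ref{F:rob} to the given model and to $(K,\cO_2,\dots,\cO_r)$. After passing to an elementary extension, we may assume that the model also carries an antichain $\cO_2',\dots,\cO_r'$ of residually $n$-deficient valuation rings, none of which contains $e$.

Since $e\in U$, we have $U\not\subseteq\cO'_j$. If $\cO'_j\subseteq U$, then $e\in\cM_U\subseteq\cO'_j$, which is false. So $U$ is incomparable with every $\cO'_j$, and so is $U'$. By maximality of $r$, the rings $U$ and $U'$ are comparable.

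If $U\subseteq U'$ we are done. If $U'\subseteq U$, then $\cM_U\subseteq\cM_{U'}\subseteq U'$.
\end{claimproof}

Let $c$ be a new constant. By the claim and compactness there is $\chi\in\Sigma$ such that
\[
\chi\wedge\sigma(U)\wedge c\in\cM_U\ \vdash\ \sigma(U')\to c\in U' .
\]
The predicate $U'$ does not occur on the left, and $U$ does not occur on the right. Craig's theorem gives an interpolant $\theta(c)$ in the language of rings with constants from $K$. Now interpret both $U$ and $U'$ as $\cO$. The two implications say that $\cM\subseteq\theta(K)\subseteq\cO$.
\end{proof}

\begin{lemma}\label{L:ext}
Let $\cO$ be a valuation ring of a field $K$, and let $X$ be definable with $\cM\subseteq X\subseteq\cO$. Then $\cO$ is externally definable.
\end{lemma}
\begin{proof}
Add to $X$ all $x\ne0$ with $x^{-1}\notin X$. These elements lie in $\cO$, because $\cM\subseteq X$. So we may assume that $x\in X$ or $x^{-1}\in X$ for every $x\in K^\times$.

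We may also assume that $K$ is infinite. Let $(K^*,\cO^*)$ be a $|K|^+$-saturated elementary extension, and let $A\subseteq\cO^*$ be the subring generated by $X^*=X(K^*)$. It is a valuation ring of $K^*$. It is the increasing union of countably many sets definable over $K$ in the language of rings. If $A=\cO^*$, then by saturation $\cO^*$ equals one of these sets, and $\cO$ is definable.

Otherwise fix $c_0\in\cO^*\setminus A$. Given a non-empty finite $F\subseteq\cO\setminus\{0\}$, choose $a_0\in F$ with $F\subseteq a_0A$, and put $c=a_0c_0\in\cO^*$. For $a\in F$ we have $c/a\notin A$, since otherwise $c_0=(c/a)(a/a_0)\in A$. Hence $a/c\in X^*$. Thus $F\subseteq cX^*$.

By saturation there is a non-zero $c\in\cO^*$ with $\cO\subseteq cX^*$. Since $cX^*\subseteq\cO^*$, we get $\cO=K\cap cX^*$.
\end{proof}

Together with Fact \ref{F:serre}, these two results prove Theorem \ref{T:A}(1). We turn to part (2).

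\begin{theorem}\label{T:top}
Let $K$ be moderate and $v$ a non-trivial valuation on $K$. Assume that the topology of some finite extension of $(K,v)$ is $n$-deficient; this holds for some $n$ if $K^h$ has dimension $>1$. Then there are a definable set $X$ and $d\in K^\times$ with
\[
d\cO\subseteq X\subseteq\cO .
\]
In particular, the sets $cX$ with $c\in K^\times$ form a basis of neighbourhoods of $0$.
\end{theorem}
\begin{proof}
The statement about $K^h$ is Lemma \ref{L:hens}.

Assume first that the topology of $v$ itself is $n$-deficient. Let $d$ be as in Lemma \ref{L:coarsen}, and let $(K^*,\cO^*)$ be an $\aleph_1$-saturated elementary extension. Theorem \ref{T:sandwich}, applied to $\cO^*[1/d]$, gives a definable $Y\subseteq K^*$ with
\[
\bigcap_md^m\cO^*\subseteq Y\subseteq\bigcup_md^{-m}\cO^* .
\]
By saturation, $d^m\cO^*\subseteq Y\subseteq d^{-m}\cO^*$ for some $m$. The existence of parameters with this property is first order. So the same formula defines, with parameters from $K$, a set $Y_0$ with $d^m\cO\subseteq Y_0\subseteq d^{-m}\cO$. Take $X=d^mY_0$.

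In general, the first case gives $d'\cO'\subseteq X'\subseteq\cO'$ in a finite extension $(K',v')$. Take $X=X'\cap K$, and use that $vK$ is cofinal in $v'K'$.
\end{proof}

In rank one we can recover the valuation ring itself, even when the residue field has dimension $\le1$.

\begin{proposition}\label{P:rankone}
Let $K$ be moderate and let $v$ be a valuation of rank one on $K$. If $\cd_\ell(K^h)>1$ for some prime $\ell\neq\operatorname{char}Kv$, then $\cO$ is externally definable.
\end{proposition}
\begin{proof}
Write $\Gamma=vK$ and $k=Kv$. Suppose first that $\Gamma=\ZZ$. Take $X$ and $d$ from Theorem \ref{T:top} and let $m=v(d)\geq0$. Then $x\in\cO$ if and only if $dx^{m+1}\in X$, so $\cO$ is definable.

Now suppose that $\Gamma$ is dense in $\RR$, and let $\rho=\dim_{\mathbb F_\ell}\Gamma/\ell\Gamma$. The $\ell$-Sylow subgroup of the inertia group of $K^h$ is $\ZZ_\ell^{\rho}$ \cite[Section 5.3]{EP}. Hence $\cd_\ell(K^h)\le\rho+\cd_\ell(k)$ by \cite[I.3.3]{Ser}. If $\rho=0$, then $k$ has dimension $>1$ and Theorem \ref{T:A}(1) applies. There remain two cases:
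\begin{enumerate}
\item[(a)] $\rho\ge2$;
\item[(b)] $\rho=1$ and $\cd_\ell(k)\ge1$.
\end{enumerate}
In case (b), some finite separable extension $k'$ of $k$ has a separable extension $k''$ of degree $\ell$.

Let $(K^*,v^*)$ be a $|K|^+$-saturated elementary extension, with value group $\Gamma^*$ and residue field $k^*$. Put
\[
\Delta=\{\delta\in\Gamma^*:\ |\delta|<\gamma\text{ for all positive }\gamma\in\Gamma\}.
\]
This is a convex subgroup. Let $\cV$ be the corresponding coarsening of $\cO^*$. Then $\cV\cap K=\cO$. The residue field $F$ of $\cV$ carries a valuation with value group $\Delta$ and residue field $k^*$.

Every coset of $\ell\Gamma$ in $\Gamma$ is dense. By saturation, every element of $\Gamma$ is therefore congruent modulo $\ell\Gamma^*$ to an element of $\Delta$. Since $\Gamma\prec\Gamma^*$, it follows that $\dim_{\mathbb F_\ell}\Delta/\ell\Delta\ge\rho$.

In case (a), $F$ is $\ell$-deficient by Lemma \ref{L:ram}(a). In case (b), Fact \ref{F:val}(3) gives a finite extension $F'$ of $F$ with value group $\Delta$ and residue field $k'k^*$. Since $k^*/k$ is regular, $k''k^*$ is a separable extension of $k'k^*$ of degree $\ell$. So $F'$ is $\ell$-deficient by Lemma \ref{L:ram}(b).

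In either case, Theorem \ref{T:sandwich} and Lemma \ref{L:ext} show that $\cV$ is externally definable in $K^*$. Hence $\cO=\cV\cap K$ is externally definable in $K$.
\end{proof}

\begin{fact}\label{F:transfer}
\begin{enumerate}
\item Expansion by externally definable sets preserves NIP \cite{Sh09} and strong dependence \cite{Sh14}.
\item The henselization of an NIP valued field is NIP \cite{AJ}.
\item The henselization of a strongly dependent valued field is strongly dependent \cite[Theorem 2]{HH}.
\end{enumerate}
\end{fact}

\begin{proof}[Proof of Theorem \ref{T:C}]
The ring $\cO$ is externally definable, by Theorem \ref{T:A}(1) in the first case and by Proposition \ref{P:rankone} in the second. Now apply Fact \ref{F:transfer}, noting that $Kv$ is interpretable in $(K,v)$.
\end{proof}

\begin{remark}
By Fact \ref{F:transfer}(1), an NIP field remains NIP when all the valuations covered by Theorem \ref{T:C} are named at once.
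\end{remark}

\begin{example}
The hypothesis on the dimension cannot be dropped from Theorem \ref{T:A}: an algebraically closed field is stable, so none of its non-trivial valuation rings is externally definable. In part (1), ``externally definable'' cannot be improved to ``definable'', as the convex hull of $\ZZ$ in a non-archimedean real closed field shows. Finally, bounded pseudo real closed fields are $\NTP$ \cite{Mon} and may have any finite number of independent orderings. So no bound $w(2)$ works for all moderate fields.
\end{example}

\section{Real places and other applications}\label{s:app}

A \emph{real place} of $K$ is a place $K\to\RR\cup\{\infty\}$. By the Baer--Krull theorem, every real place is the standard part map of some ordering. The next proposition completes the proof of Theorem \ref{T:A}.

\begin{proposition}\label{P:real}
Let $K$ be moderate.
\begin{enumerate}
\item For every ordering of $K$ there are a definable set $X$ and an integer $m\geq1$ with $[-1/m,1/m]\subseteq X\subseteq[-m,m]$. In particular, the order topology is definable.
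\item Every archimedean ordering of $K$ is definable.
\item $K$ has at most $w(2)$ real places.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Let $(K^*,<)$ be an $\aleph_1$-saturated elementary extension, and let $\cV$ be the convex hull of $\ZZ$ in $K^*$. Its residue field is ordered, so the pair $(T^2+1,-1)$ shows that $\cV$ is residually $2$-deficient. Theorem \ref{T:sandwich} gives a definable $Y$ with $\cM_\cV\subseteq Y\subseteq\cV$. By saturation, $[-1/m,1/m]\subseteq Y\subseteq[-m,m]$ for some $m$. The existence of such parameters descends to $K$.

(2) Let $Y=(2m)^{-1}X$. This is a neighbourhood of $0$ contained in $[-1/2,1/2]$. The rational squares are dense in the positive reals. Hence $x>0$ if and only if $xz^2-1\in Y$ for some $z\in K$.

(3) Let $\lambda_1,\dots,\lambda_r$ be distinct real places, coming from orderings $<_1,\dots,<_r$. Pass to an $\aleph_1$-saturated elementary extension of $(K,<_1,\dots,<_r)$, and let $\cV_i$ be the $<_i$-convex hull of $\ZZ$.

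Let $i\ne j$ and choose $x\in K$ with $\lambda_i(x)\ne\lambda_j(x)$. Applying a suitable element of $\mathrm{PGL}_2(\QQ)$ to $x$, we find $y\in K$ with
\[
|\lambda_i(y)|<1<|\lambda_j(y)|\le\infty .
\]
The powers of $y$ lie in $[-1,1]$ for $<_i$, and their absolute values exceed any given integer for $<_j$. By saturation $\cV_i\not\subseteq\cV_j$. So the $\cV_i$ form an antichain, and Corollary \ref{C:width} applies.
\end{proof}

For algebraic extensions of $\QQ$, the Hasse principle makes the picture complete. For a place $v$ of such a field $K$, let $K_v$ be the union of the completions at $v$ of the number fields contained in $K$.

\begin{proposition}\label{P:alg}
Let $K$ be a moderate algebraic extension of $\QQ$, and let $\ell$ be a prime. Then $\Br(K_v)[\ell]\ne0$ for only finitely many places $v$, and the topology of each of these places is definable. Moreover, $\Br(K)[\ell]$ is finite.

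If $K$ defines the topology of none of its places, then $K$ has cohomological dimension $\le1$.
\end{proposition}
\begin{proof}
The archimedean places are covered by Proposition \ref{P:real}. Let $v$ lie over $p$. By local class field theory, $\Br(K_v)[\ell]$ has order $1$ or $\ell$, and it is trivial if $\ell^\infty$ divides $[K_v:\QQ_p]$. So if it is non-trivial, then $vK\ne\ell vK$ and $Kv$ has an extension of degree $\ell$. By Lemma \ref{L:ram}(b), the topology of $v$ is then $\ell$-deficient. Distinct places induce distinct topologies, so the first assertion follows from Corollary \ref{C:fintop} and Theorem \ref{T:top}.

Next, the map $\Br(K)\to\prod_v\Br(K_v)$ is injective. Indeed, let $\alpha\ne0$ be defined over a number field $F\subseteq K$. For each number field $F'$ between $F$ and $K$, consider the set of places of $F'$ at which $\alpha$ is non-trivial. It is finite, and it is non-empty by the Albert--Brauer--Hasse--Noether theorem. A point of the inverse limit of these sets is a place of $K$ at which $\alpha$ survives. It follows that $\Br(K)[\ell]$ is finite.

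Finally, suppose that $\Br(K')\neq0$ for some finite extension $K'/K$. Applying the above to $K'$, we find a place of $K'$ with definable topology. Its restriction to $K$ has a topology definable in $K$.
\end{proof}

Our bounds can also be used in the other direction.

\begin{proposition}
Let $R$ be a Noetherian domain of Krull dimension at least $2$. Then the fraction field $K$ of $R$, as a pure field, has $\mathrm{TP}_2$ and has $\mathrm{IP}_k$ for every $k$.
\end{proposition}
\begin{proof}
After localizing, we may assume that $R$ is local of dimension $2$. It then has infinitely many primes $\mathfrak q$ of height one.

By the Krull--Akizuki theorem, each $R_{\mathfrak q}$ is dominated by a discrete valuation ring $\cO_{\mathfrak q}$ of $K$ whose residue field is finite over the fraction field of $R/\mathfrak q$. The same theorem, applied to $R/\mathfrak q$, shows that this residue field carries a discrete valuation of rank one.

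The composite valuation on $K$ has value group $\ZZ\times\ZZ$, and it induces the same topology as $\cO_{\mathfrak q}$. By Lemma \ref{L:ram}(a) this topology is $2$-deficient. Distinct primes $\mathfrak q$ give distinct topologies. So $K$ is not moderate, by Corollary \ref{C:fintop}.
\end{proof}

We end with the case that our method does not reach.

\begin{question}
Let $K$ be an NIP field of dimension $>1$. Must some elementary extension of $K$ carry a non-trivial valuation whose residue field has dimension $>1$?
\end{question}

By Theorem \ref{T:A}, a positive answer would imply that every NIP field either has dimension $\le1$ or carries a definable V-topology. Proposition \ref{P:alg} establishes this dichotomy for algebraic extensions of $\QQ$.

\end{document}
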